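\documentclass[twoside,centertags]{amsart}
\usepackage{amssymb,amscd,mathrsfs}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}[1]{\mathscr{#1}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\hD}{\widehat{\mathbb{D}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\Der}{\mathbf{Der}}
\newcommand{\St}{\mathbf{St}}
\newcommand{\Ex}{\mathbf{Ex}}
\newcommand{\Dir}{\mathbf{Dir}_{f}}
\newcommand{\Sp}{\mathbf{Sp}}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\To}{\longrightarrow}
\DeclareMathOperator{\ho}{Ho}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Perf}{Perf}
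\DeclareMathOperator{\Cell}{Cell}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{$K$-theory is an invariant of triangulated derivators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a $K$-theory spectrum for triangulated derivators on finite direct categories. It is functorial in the stable homotopy category, it is invariant under equivalences, and it has the three properties that Maltsiniotis asked of derivator $K$-theory: comparison, localization and additivity. In particular, the derivator determines the Waldhausen $K$-theory spectrum. We also show that the derivator does not determine the underlying homotopy theory, and that no theory with these properties can be a strict functor to spaces.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{derivator} of a homotopy theory $\C{C}$, in the sense of Grothendieck \cite{Gro90}, Heller \cite{Hel88} and Franke \cite{Fra96}, is the system of homotopy categories of diagrams $\D_{\C{C}}(I)=\ho(\C{C}^{I})$. Here $\C{C}$ may be a Waldhausen category or an $\infty$-category. The homotopy theories which occur in $K$-theory only have finite colimits, so $I$ ranges over the $2$-category $\Dir$ of finite direct categories, and the derivator is a $2$-functor to small categories,
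$$\D\colon\Dir^{\op}\To\mathbf{Cat}.$$
The axioms of a \emph{triangulated derivator} \cite{Mal07} describe the stable case without reference to a model $\C{C}$. Every small stable $\infty$-category gives an example. So does every exact category $\C{E}$, through its bounded complexes \cite{Kel07}, and we write $\D^{b}(\C{E})$ for this derivator.

Schlichting \cite{Sch02} proved that no $K$-theory of triangulated categories can both agree with Quillen's and satisfy localization. Maltsiniotis \cite{Mal07} proposed that triangulated derivators do carry such a theory. He defined a space $K(\D)$ and conjectured that it has three properties: \emph{comparison} with Quillen's $K$-theory, \emph{localization} and \emph{additivity}. Additivity is a theorem of Cisinski and Neeman \cite{CN08}. The map from Waldhausen's $K_n(\C{C})$ to $K_n(\D_{\C{C}})$ is bijective for $n\leq1$ \cite{Mal07,Mur08} and surjective for $n=2$ \cite{Rap22}.

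Other results have pointed against the proposal. To\"en and Vezzosi \cite{TV04} observed that Waldhausen's functor to spaces does not factor through the $2$-category of derivators. Muro and Raptis \cite{MR11} found two differential graded algebras which Waldhausen's $K$-groups distinguish and Maltsiniotis's do not, and they showed that $K(\D)$ cannot satisfy comparison and localization together. In \cite{MR17} they recovered Waldhausen's $K$-theory from a construction which is not invariant under equivalences of derivators, and proved that its best invariant approximation is again $K(\D)$.

These results leave open whether some other invariant of derivators has the three properties. Our main theorem provides one.

A morphism of triangulated derivators, i.e.\ a pseudo-natural transformation, is \emph{exact} if it preserves zero objects and cocartesian squares. Let $\Der$ be the $(2,1)$-category of triangulated derivators, exact morphisms and invertible modifications. Let $\St$ be the $\infty$-category of small stable $\infty$-categories and exact functors. A sequence $\D'\to\D\to\D''$ in $\Der$ is \emph{short exact} if, for each $I$, it identifies $\D'(I)$ with a thick subcategory of $\D(I)$ and $\D''(I)$ with the Verdier quotient. A functor is \emph{finitary} if it preserves filtered colimits.

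\begin{thm}\label{main}
There is a functor to the stable homotopy category,
$$\KK\colon\Der\To\ho(\Sp),$$
with the following properties.
\begin{enumerate}
\item \emph{Comparison.} There is a natural isomorphism $\KK(\D_{\C{C}})\cong K(\C{C})$ with the Waldhausen $K$-theory spectrum, for $\C{C}$ in $\St$. In particular, $\KK(\D^{b}(\C{E}))$ is naturally isomorphic to Quillen's $K(\C{E})$ for every exact category $\C{E}$.
\item \emph{Localization.} Every short exact sequence induces a natural exact triangle
$$\KK(\D')\To\KK(\D)\To\KK(\D'')\To\Sigma\KK(\D').$$
\item \emph{Additivity.} Source and cone induce an isomorphism
$$\KK(\D([1]\times-))\cong\KK(\D)\oplus\KK(\D).$$
\end{enumerate}
Up to unique isomorphism, $\pi_n\KK$ is the only finitary extension of Waldhausen's $K_n$ to $\Der$.
\end{thm}

Being defined on $\Der$, the functor $\KK$ identifies isomorphic morphisms and inverts equivalences. Neither the derivators nor the morphisms are assumed to have models. The theorem also has a consequence outside the stable setting. We call a class of weak equivalences \emph{saturated} if it contains all maps which are invertible in the homotopy category.

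\begin{cor}\label{waldhausen}
Let $\C{W}$ and $\C{W}'$ be Waldhausen categories with cylinders and saturated weak equivalences. If $\D_{\C{W}}$ and $\D_{\C{W}'}$ are equivalent, then so are the spectra $K(\C{W})$ and $K(\C{W}')$.
\end{cor}

The closest positive result known to us is the description of the groups $K_n(\C{C})$ in terms of binary complexes, due to Kasprowski and Winges \cite{KW19} after Grayson \cite{Gra12}. It involves only finite diagrams, and so it suggests the invariance of the individual groups for derivators with a model. Our method is different and does not use any particular construction of $K$-theory. We determine exactly what a triangulated derivator remembers.

\begin{thm}\label{universal}
The functor $\St\to\Der$, $\C{C}\mapsto\D_{\C{C}}$, is the universal finitary functor to a $(2,1)$-category. That is, for every $(2,1)$-category $\C{Y}$ with filtered colimits, restriction is an equivalence from finitary functors $\Der\to\C{Y}$ to finitary functors $\St\to\C{Y}$.
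\end{thm}

Hence $K$-theory sends a derivator to an ind-object in the homotopy $2$-category of finite spectra. By the theory of phantom maps \cite{Ada71,Nee97,CS98}, this is just enough coherence to determine a spectrum up to canonical isomorphism in $\ho(\Sp)$. The same argument applies to nonconnective $K$-theory, $THH$ and $TC$, see Remark \ref{others}.

If infinite diagrams are allowed, a homotopy theory can be reconstructed from its derivator, by theorems of Renaudin \cite{Ren09}, Arlin \cite{Arl} and Kaledin \cite{Kal24} in various settings. Arlin and Kaledin both expected this to fail for finite diagrams. We show that it fails even for differential graded algebras, so Corollary \ref{waldhausen} is not a case of a reconstruction theorem.

Let $R$ be a valuation domain whose value group is the lexicographic sum $\bigoplus_{\omega_2}\Z$, and let $\mathfrak{m}$ be its maximal ideal. This ideal has projective dimension $3$ \cite{Oso67}, so there is a nonzero map $\theta\colon\mathfrak{m}\to G[3]$ in the derived category for some $R$-module $G$. Let $M$ be the fiber of $\theta$ and let $A=R\ltimes M[1]$ be the trivial square-zero extension. Let $B=H_*(A)$, with zero differential.

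\begin{thm}\label{example}
The triangulated derivators of $\Perf(A)$ and $\Perf(B)$ are equivalent, but these two $\infty$-categories are not.
\end{thm}

Finally, the passage to the homotopy category in Theorem \ref{main} cannot be avoided. The next result extends the second theorem of \cite{MR11} from Maltsiniotis's construction to all possible constructions.

\begin{thm}\label{nogo}
Let $F$ be a functor from the ordinary category of triangulated derivators and exact morphisms to pointed spaces, which takes equivalences to weak equivalences and short exact sequences to homotopy fibrations. Then $F(\D^{b}(\C{E}))$ is not naturally weakly equivalent to the Quillen $K$-theory space of $\C{E}$.
\end{thm}

\section{Diagrams indexed by simplicial sets}

We identify categories with their nerves, and $\infty$-categories are quasi-categories \cite{Lur09,Lur17}. A simplicial set is \emph{finite} if it has finitely many non-degenerate simplices, and a category is finite direct if its nerve is finite. We code finite objects by hereditarily finite sets, so that $\Dir$ is countable. Limits and colimits of categories are pseudo-limits and pseudo-colimits. Our diagrams are covariant; replacing $I$ by $I^{\op}$ gives the convention of \cite{Mal07,MR11}.

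Let $e$ be the terminal category. We use the following axioms of a triangulated derivator. It takes finite coproducts to products. Isomorphisms in $\D(I)$ are detected at the objects of $I$. Each restriction $u^*$ has adjoints $u_!$ and $u_*$, given by the pointwise formulas. The functor $\D(I\times[1])\to\D(I)^{[1]}$ is full and essentially surjective (\emph{strongness}). Finally, $\D(e)$ has a zero object, and cartesian and cocartesian squares coincide.

We refer to \cite{Gro13} for the basic consequences. The shifts $\D(I\times-)$ and the opposite of $\D$ are triangulated derivators. The categories $\D(I)$ are triangulated, and restrictions, Kan extensions and exact morphisms give exact functors. Restriction along a right adjoint does not change homotopy colimits.

\begin{lem}\label{generation}
Let $N\subset\D(e)$ be a thick subcategory. The objects of $\D(I)$ with values in $N$ form the triangulated subcategory generated by the objects $a_!t$, for $a\colon e\to I$ and $t$ in $N$.
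\end{lem}

\begin{proof}
We have $(a_!t)_b=\bigoplus_{I(a,b)}t$. Suppose that $x$ vanishes outside a cosieve $U$, and let $a$ be an object of $U$ which receives no arrow from the others. Then the cone of $a_!x_a\to x$ vanishes outside $U\setminus\{a\}$, and we conclude by induction.
\end{proof}

An exact morphism commutes with each $a_!$, by the formula in this proof. By the lemma it therefore commutes with each $u_!$, and dually with each $u_*$. It follows that $\Der$ has filtered colimits, computed levelwise: the adjunctions pass to the colimit, and each instance of an axiom involves finitely many objects and morphisms. The functor $\St\to\Der$ is finitary, because the shapes $I$ are finite and filtered colimits in $\St$ are those of the underlying $\infty$-categories \cite[1.1.4.6]{Lur17}.

For a simplicial set $X$ we define
$$\D\ang{X}=\lim_{f\colon I\to X}\D(I),$$
where $I$ ranges over the ordinary category underlying $\Dir$. An object is a family of objects $x_f\in\D(I)$ with isomorphisms $u^*x_f\cong x_{fu}$ which satisfy the unit and cocycle conditions. A morphism is invertible if it is so at the vertices of $X$. We have $\D\ang{I}\simeq\D(I)$, and $\D\ang{-}$ takes directed unions to limits.

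\begin{lem}\label{yoneda}
For every small $\infty$-category $\C{C}$, the category of pseudo-natural transformations $\D_{\C{C}}\to\D$ and modifications is isomorphic to $\D\ang{\C{C}}$.
\end{lem}

\begin{proof}
The objects of $\D_{\C{C}}(I)$ are the maps $I\to\C{C}$, so a transformation gives an object $x$ of $\D\ang{\C{C}}$. A morphism $f_0\to f_1$ in $\D_{\C{C}}(I)$ is represented by some $h\colon I\times[1]\to\C{C}$. Compatibility with $2$-cells forces its image to be
$$x_{f_0}\cong0^*x_h\To1^*x_h\cong x_{f_1}.$$
Conversely, for any $x$ this formula respects homotopies and composition, as we see by evaluating $x$ on maps $I\times[2]\to\C{C}$. Pseudo-naturality follows by restriction along the functors $u\times[1]$, and compatibility with $2$-cells by restriction along functors $J\times[1]\to I$. The formula also shows that a morphism in $\D\ang{\C{C}}$ is natural with respect to $h$, so it is a modification.
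\end{proof}

We call a square of categories \emph{weakly cartesian} if the functor from its initial vertex to the pullback is full and essentially surjective. The aim of this section is the following result.

\begin{prop}\label{extension}
On finite simplicial sets, $\D\ang{-}$ has these properties.
\begin{enumerate}
\item It takes pushouts along monomorphisms to weakly cartesian squares.
\item It takes pushouts of inner horn inclusions to equivalences.
\item The functor $\D\mapsto\D\ang{X}$ is finitary. If all $\D(I)$ are countable, then $\D\ang{X}$ is equivalent to a countable category.
\item For $\C{C}$ in $\St$, the canonical functor $\ho(\C{C}^X)\to\D_{\C{C}}\ang{X}$ is an equivalence.
\end{enumerate}
\end{prop}

The proof reduces everything to finite posets, for which we have a gluing lemma. We write $[w,w']_S$ for the morphisms between the restrictions of $w$ and $w'$ to $S$.

\begin{lem}\label{gluing}
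Consider a commutative square of finite posets
$$\begin{CD}S@>i>>P\\@VgVV@VVfV\\S'@>>i'>P'\end{CD}$$
where $i$ and $i'$ are inclusions of sieves and $f$ restricts to an isomorphism $P\setminus S\cong P'\setminus S'$. Whenever $u\in P\setminus S$ and $f(u)$ lies above some element of $S'$, assume that there is a greatest $r\in S$ below $u$, and that $g(r)$ is the greatest element of $S'$ below $f(u)$. Then $\D$ takes the square to a weakly cartesian square, and for $w,w'$ in $\D(P')$ there is a Mayer--Vietoris exact sequence
$$\cdots\to[\Sigma w,w']_S\to[w,w']_{P'}\to[w,w']_P\oplus[w,w']_{S'}\to[w,w']_S\to\cdots.$$
Moreover, for $\C{C}$ in $\St$, the functor $\C{C}^{(-)}$ takes the square to a cartesian square of $\infty$-categories.
\end{lem}

\begin{proof}
An object which vanishes on a sieve is the left Kan extension of its restriction to the complement. Hence $f^*$ is an equivalence from objects vanishing on $S'$ to objects vanishing on $S$, and $[n,w']_{P'}\cong[n,w']_P$ if $n$ vanishes on $S'$. Moreover, the base change map $i_!g^*\to f^*i'_!$ is invertible, by the hypothesis and the pointwise formula. Thus restriction gives isomorphisms
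$$[i'_!y,w']_{P'}\cong[y,w']_{S'},\qquad[i'_!y,w']_{P}\cong[y,w']_{S}.$$
Apply $[-,w']_{P'}\to[-,w']_P$ to the exact triangle on $i'_!i'^*w\to w$, whose third term vanishes on $S'$. We obtain a map of long exact sequences in which every third map is invertible. This gives the Mayer--Vietoris sequence, and hence fullness.

Now let $y\in\D(S')$, $z\in\D(P)$ and $\varphi\colon g^*y\cong i^*z$. The adjoint of $\varphi$ is a map $f^*i'_!y\cong i_!g^*y\to z$, whose fiber vanishes on $S$. By the above, the map from this fiber to $f^*i'_!y$ is isomorphic to the image under $f^*$ of a map $n\to i'_!y$, where $n$ vanishes on $S'$. Let $w$ be the cone of the latter. Then $i'^*w\cong y$, and $f^*w\cong z$ under $f^*i'_!y$. So $w$ lifts $(y,z,\varphi)$.

For $\D=\D_{\C{C}}$ this also shows that $\C{C}^{P'}\to\C{C}^{P}\times_{\C{C}^{S}}\C{C}^{S'}$ is essentially surjective. The square of mapping spectra from $w$ to $w'$ is cartesian if $w$ vanishes on $S'$ or if $w=i'_!y$, by the first paragraph. Hence it is cartesian for all $w$.
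\end{proof}

The lemma applies, for instance, when $P'$ is the union of two sieves with exactly one common element. By duality, its conclusions also hold for two such cosieves.

We next attach a finite poset $\xi X$ to each finite simplicial set $X$. It is the double subdivision used by Thomason \cite{Tho80} and by Barwick and Kan \cite{BK12}, and we prove what we need about it.

A \emph{chain} in $[n]$ is a non-empty set $c$ of non-empty subsets of $[n]$, totally ordered by inclusion. Let $v(c)$ be the minimum of the smallest member of $c$. If $c\subset c'$ then $v(c)\leq v(c')$. Monotone maps $\alpha$ act on chains by taking images, and $v(\alpha c)=\alpha v(c)$.

The elements of $\xi X$ are the pairs $(x,c)$, where $x\in X_n$ is non-degenerate and $c$ is a chain in $[n]$ with $[n]\in c$. An arbitrary simplex $x\in X_n$ and an arbitrary chain $c$ in $[n]$ also determine an element. Namely, let $\sigma$ be the largest member of $c$, write $x|_\sigma=s^*y$ with $s$ surjective and $y$ non-degenerate, and put $[x,c]=(y,sc)$. The Eilenberg--Zilber lemma gives $[\alpha^*x,c]=[x,\alpha c]$.

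We declare the elements below $[x,c]$ to be the $[x,c']$ with $c'\subset c$. This does not depend on the representative, since the subchains of $sc$ are the images of the subchains of $c$. It is a partial order, since passing to a proper subchain of the canonical representative shortens the chain. A map $f$ of simplicial sets acts by $[x,c]\mapsto[fx,c]$.

\begin{lem}\label{projection}
There is a natural simplicial map $\pi\colon\xi X\to X$ such that, for chains $c_0\subset\cdots\subset c_m$,
$$\pi([x,c_0]\leq\cdots\leq[x,c_m])=(v(c_0),\dots,v(c_m))^*x.$$
\end{lem}

\begin{proof}
Every simplex of $\xi X$ has this form, so we only have to show that the right hand side is well defined. It is compatible with the relation $[\alpha^*x,c]=[x,\alpha c]$, so we may fix $(x,c_m)$ to be the canonical representative of the last vertex.

Suppose that $c,c'\subset c_m$ and $[x,c]=[x,c']$. Their largest members are comparable, say $\sigma\subset\sigma'$. Write $x|_{\sigma'}=s^*y$ with $s$ surjective and $y$ non-degenerate. Then $[y,sc]=(y,sc')$. For dimension reasons $s|_\sigma$ is surjective, and therefore $sc=sc'$. In particular $[x,c\cup c']=[x,c]$.

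Thus it is enough to compare two representing sequences with $c_j\subset c'_j$ for all $j$. Changing one term at a time, starting from the top, we may assume that they differ in a single term $c\subset c'$. Take $\sigma'$, $s$ and $y$ as above. Every chain in the two sequences either contains $c'$ or is contained in it, so its image under $v$ lies in $\sigma'$. Since $x|_{\sigma'}=s^*y$ and $sv(c)=v(sc)=v(sc')=sv(c')$, the two simplices of $X$ are equal.
\end{proof}

An arrow of $\xi X$ is \emph{marked} if it can be written as $[x,c]\leq[x,c']$ with $c\subset c'$ and $v(c)=v(c')$. The map $\pi$ takes marked arrows to degenerate edges. Let
$$\hD(X)\subset\D(\xi X)$$
be the full triangulated subcategory of objects which invert the marked arrows. Define $\widehat{\C{C}}(X)\subset\C{C}^{\xi X}$ in the same way for $\C{C}$ in $\St$.

\begin{lem}\label{halfexact}
A pushout of finite simplicial sets along a monomorphism is taken to a weakly cartesian square by $\hD$, and to a cartesian square by $\widehat{\C{C}}$.
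\end{lem}

\begin{proof}
Let $X\subset Y$ and $f\colon Y\to Y'=Y\cup_XX'$. Then $\xi X\subset\xi Y$ and $\xi X'\subset\xi Y'$ are sieves, and $(y,c)\mapsto(fy,c)$ is a bijection between their complements. Given $(y,c)\notin\xi X$, let $c_X=\{\sigma\in c\;;\;y|_\sigma\in X\}$. For $c'\subset c$, each of the conditions $[y,c']\in\xi X$ and $[fy,c']\in\xi X'$ is equivalent to $c'\subset c_X$. It follows that the bijection is an isomorphism of posets, and that Lemma \ref{gluing} applies, with $r=[y,c_X]$ when $c_X\neq\varnothing$. Finally, every marked arrow of $\xi Y'$ is the image of a marked arrow of $\xi Y$ or $\xi X'$.
\end{proof}

\begin{lem}\label{subdivision}
For $I$ in $\Dir$, the functor $\pi^*\colon\D(I)\to\hD(I)$ is an equivalence.
\end{lem}

\begin{proof}
Call a functor $u\colon J\to I$ a \emph{collapse} if $u^*$ is an equivalence onto the objects which invert all arrows that $u$ sends to identities. If $u$ is surjective on objects then $u^*$ is conservative. In that case it suffices to check that the unit $x\to u^*u_!x$ is invertible for all such objects $x$, or that the counit $u^*u_*x\to x$ is.

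The non-degenerate simplices of $I$ have distinct vertices and non-degenerate faces. They form a poset $\sd I$, and the last vertex defines a functor $\ell\colon\sd I\to I$. We claim that $\ell$ is a collapse. The inclusion $\ell^{-1}(a)\subset(\ell\downarrow a)$ has a left adjoint, which appends the structure arrow to a simplex unless that arrow is an identity. Hence $(\ell_!x)_a$ is the homotopy colimit of $x$ over $\ell^{-1}(a)$. This poset has an initial object. If $x$ inverts its arrows, then $x$ is constant on it and each value maps isomorphically to the homotopy colimit. The claim follows. By duality, the first vertex defines a collapse $\phi\colon Q=(\sd I)^{\op}\to I$.

Now $\xi I=\sd Q$, and $\pi$ is the composite $\sd Q\to Q\to I$ of $\ell$ and $\phi$. Since $\ell$ is surjective on arrows, $\pi$ is a collapse. The arrows which it sends to identities are exactly the marked ones.
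\end{proof}

\begin{lem}\label{horns}
The functor $\hD$ takes pushouts of inner horn inclusions to equivalences.
\end{lem}

\begin{proof}
Let $\C{M}$ be the class of monomorphisms of finite simplicial sets that $\hD$ takes to equivalences. It has the two-out-of-three property, and we first show that it is closed under pushouts. By Lemma \ref{halfexact}, a pushout of a map in $\C{M}$ induces an exact functor which is full and essentially surjective, and which is clearly conservative. Such a functor is faithful. Indeed, if it kills $a\colon x\to y$, then the map from $y$ to the cone of $a$ becomes a split monomorphism. By fullness and conservativity that map was already a split monomorphism, so $a=0$.

Next, let $L^n\subset\Delta^n$ be the union of the edges $i'=\{i,i+1\}$. Then $\xi L^n=\sd Q$, where
$$Q=(0\leftarrow0'\to1\leftarrow1'\to\cdots\to n).$$
As in the previous proof, $L^n\subset\Delta^n$ is in $\C{M}$ provided that the first vertex functor $\phi\colon Q\to[n]$ is a collapse. Let $x\in\D(Q)$ invert the arrows $i'\to i$. The object $(\phi_*x)_i$ is the homotopy limit of $x$ over $Q_i=\phi^{-1}\{i,\dots,n\}$. For $i<n$ this poset is the union of the cosieves $Q_{i+1}$ and $(i\leftarrow i'\to i+1)$, which meet in $i+1$. The Mayer--Vietoris sequence for maps from constant diagrams to $x$ gives $(\phi_*x)_i\cong x_{i'}\cong x_i$, by descending induction on $i$. So $\phi$ is a collapse.

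The rest is a standard argument, compare \cite{JT07}. The inclusion $L^n\subset L^n\cup d_0\Delta^n$ is a pushout of $L^{n-1}\subset\Delta^{n-1}$, so $L^n\cup d_0\Delta^n\subset\Delta^n$ is in $\C{M}$. For $n\geq2$, the inclusion $L^n\cup d_0\Delta^n\subset d_0\Delta^n\cup d_n\Delta^n$ is a pushout of the last map for $n-1$. Put $\Lambda^T=\bigcup_{t\in T}d_t\Delta^n$, where $\{0,n\}\subset T\subsetneq[n]$. We have shown that $\Lambda^T\subset\Delta^n$ is in $\C{M}$ for $T=\{0,n\}$. If $t\notin T$ and $T\cup\{t\}\neq[n]$, then $\Lambda^T\subset\Lambda^{T\cup\{t\}}$ is a pushout of $\Lambda^T\cap d_t\Delta^n\subset d_t\Delta^n$, which has the same form in dimension $n-1$. By induction on $n$ and $T$, all the inclusions $\Lambda^T\subset\Delta^n$ are in $\C{M}$. The inner horns are among them.
\end{proof}

\begin{proof}[Proof of Proposition \ref{extension}]
Evaluation at $\pi\colon\xi X\to X$ defines a functor $\epsilon\colon\D\ang{X}\to\hD(X)$, pseudo-natural in $X$ and $\D$. It fits into a square which commutes up to canonical isomorphism,
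$$\begin{CD}\D\ang{X}@>\sim>>\lim_{I\to X}\D\ang{I}\\@V{\epsilon}VV@VV{\sim}V\\\hD(X)@>>>\lim_{I\to X}\hD(I).\end{CD}$$
The right arrow is an equivalence by Lemma \ref{subdivision}. So $\D\ang{X}$ is a retract of $\hD(X)$, pseudo-naturally in both variables. The properties (1)--(3) pass to retracts. For $\hD$, the first two are Lemmas \ref{halfexact} and \ref{horns}. The third holds because $\hD(X)$ is defined in $\D(\xi X)$ by the invertibility of finitely many arrows.

For (4), consider $\pi^*\colon\C{C}^X\to\widehat{\C{C}}(X)$. If $X=\Delta^n$, it is an exact functor which is an equivalence on homotopy categories by Lemma \ref{subdivision}, so it is an equivalence. By Lemma \ref{halfexact} and induction over the skeleta, it is an equivalence for all finite $X$. On homotopy categories it is the composite of the functor in (4) with $\epsilon$. Thus $\epsilon$ has a right inverse as well as a left inverse, and (4) follows.
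\end{proof}

\section{The proof of Theorem \ref{universal}}

We begin with countable derivators. The argument follows Brown's proof of his representability theorem \cite{Bro62}; see \cite{Kal24} for a version with infinite diagrams.

\begin{prop}\label{countable}
Let $\D$ be a triangulated derivator such that all $\D(I)$ are countable. Then $\D\simeq\D_{\C{C}}$ for some $\C{C}$ in $\St$.
\end{prop}

\begin{proof}
We construct a simplicial set $\C{C}$ and an object $x\in\D\ang{\C{C}}$ with the following property.
\begin{itemize}
\item[$(*)$] Given finite simplicial sets $X\subset Y$, a map $f\colon X\to\C{C}$, an object $y\in\D\ang{Y}$ and an isomorphism $\varphi\colon f^*x\cong y|_X$, there are an extension $g\colon Y\to\C{C}$ of $f$ and an isomorphism $g^*x\cong y$ extending $\varphi$.
\end{itemize}
It will be the union of finite simplicial sets $\varnothing=X_0\subset X_1\subset\cdots$ equipped with objects $x_m\in\D\ang{X_m}$ and isomorphisms $x_{m+1}|_{X_m}\cong x_m$. A single problem of the form $(*)$ for $(X_m,x_m)$ is solved by taking $X_{m+1}=X_m\cup_XY$ and gluing $x_m$ to $y$, using Proposition \ref{extension}\,(1). By part (3) of that proposition, each stage has countably many problems up to isomorphism. So we can arrange that each of them is solved at some later stage.

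By $(*)$ and Proposition \ref{extension}\,(2), $\C{C}$ is a quasi-category. By Lemma \ref{yoneda}, $x$ is a morphism $\D_{\C{C}}\to\D$. It is essentially surjective at $I$, by $(*)$ for $\varnothing\subset I$. It is full by strongness and $(*)$ for $I\times\partial\Delta^1\subset I\times\Delta^1$.

To see that it is faithful, let $h,h'\colon I\times\Delta^1\to\C{C}$ represent parallel morphisms with the same image. By strongness there is an isomorphism $h^*x\cong h'^*x$ which is the identity on $I\times\partial\Delta^1$. Let $Z=\Delta^2/\Delta^{\{0,1\}}$, with boundary $\partial Z=\Delta^1\cup_{\partial\Delta^1}\Delta^1$. The fullness in Proposition \ref{extension}\,(1) gives $(h,h')^*x\cong(h,h)^*x$ in $\D\ang{I\times\partial Z}$. The map $(h,h)$ extends to $I\times Z$, hence so does $(h,h')$ by $(*)$. Thus $h$ and $h'$ are homotopic, and $\D_{\C{C}}\simeq\D$.

It remains to show that $\C{C}$ is stable; compare \cite[\S4]{Rap22}. For objects $a,b$ of $\C{C}^I$ and a finite poset $J$, the set of free homotopy classes $[J,\Map(a,b)]$ is the set of morphisms in $\D(I\times J)$ between the pullbacks of $a$ and $b$. Let $J$ be a poset model of $S^n$, $n\geq1$, and form $J\vee J$ at a minimal element. In the Mayer--Vietoris sequence for $\D(I\times-)$, the restrictions from $J$ to that element are surjective. Hence
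$$[S^n\vee S^n,\Map(a,b)]\To[S^n,\Map(a,b)]\times[S^n,\Map(a,b)]$$
is injective. For $\alpha\in\pi_n$ and $\delta\in\pi_1$ at any base point, the pairs $(\alpha,\alpha)$ and $(\alpha,\delta\cdot\alpha)$ are therefore in the same $\pi_1$-orbit, so $\delta\cdot\alpha=\alpha$. Thus $\pi_1$ acts trivially on all homotopy groups of these mapping spaces. A map between two such spaces is then a weak equivalence as soon as it is bijective on $[J,-]$ for all $J$.

Let $p\colon I\to e$ and represent the unit by an arrow $a\to p^*p_!a$ of $\C{C}^I$. For $d$ in $\C{C}$, the induced map $\Map(p_!a,d)\to\Map(a,p^*d)$ is bijective on $[J,-]$, because Kan extension in the variable $I$ commutes with restriction along $J\to e$. So $p_!a$ is a colimit of $a$ in $\C{C}$. Dually, $p_*a$ is a limit. Hence $\C{C}$ has finite limits and colimits, and they are those of $\D$. It follows that $\C{C}$ is pointed and that its cartesian and cocartesian squares coincide.
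\end{proof}

\begin{cor}\label{models}
Every triangulated derivator is a filtered colimit in $\Der$ of derivators equivalent to some $\D_{\C{C}}$ with $\C{C}$ in $\St$.
\end{cor}

\begin{proof}
A $2$-functor $\Dir^{\op}\to\mathbf{Cat}$ is a structure for a countable many-sorted language. The axioms of a triangulated derivator are first order sentences, when adjoints are expressed by universal arrows. Being a zero object and being a cocartesian square are first order properties. So elementary substructures of $\D$ are triangulated derivators, and the inclusions between them are exact. By the L\"owenheim--Skolem theorem, $\D$ is the directed union of its countable elementary substructures.
\end{proof}

The corollary does not say that the filtered diagram lifts to $\St$, and we will not need this. We write $\Pi$ for the fundamental groupoid and $\C{X}^c$ for the compact objects of an $\infty$-category $\C{X}$.

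\begin{prop}\label{compact}
We have $\St=\Ind(\St^c)$. If $\C{C}$ is compact in $\St$, then $\D_{\C{C}}$ is compact in $\Der$, and for all $\C{C}'$ in $\St$ there is an equivalence
$$\Pi\Map_{\St}(\C{C},\C{C}')\stackrel{\sim}\To\Der(\D_{\C{C}},\D_{\C{C}'}).$$
\end{prop}

\begin{proof}
Let $\C{C}$ be any object of $\St$ and let $X$ range over its finite simplicial subsets. A diagram of shape $X$, in a stable $\infty$-category or in a derivator, is \emph{admissible} if it vanishes at the vertices which are zero in $\C{C}$, and is cocartesian on the squares $[1]\times[1]\to X$ which are cocartesian in $\C{C}$. These are finitely many conditions. Let $M_X(\D)$ be the groupoid of admissible objects of $\D\ang{X}$. It is finitary in $\D$ by Proposition \ref{extension}\,(3), and Lemma \ref{yoneda} gives
\begin{equation}\label{limit}
\Der(\D_{\C{C}},\D)\simeq\lim_XM_X(\D).
\end{equation}

There is a universal admissible diagram $X\to\C{C}_X$ in a stable $\infty$-category. It is obtained from the free stable $\infty$-category on $X$ as the Verdier quotient by the vertices above and the total cofibers of the squares above. By the universal property, $\C{C}_X$ is compact and $\C{C}=\colim_X\C{C}_X$. This proves the first claim.

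By Proposition \ref{extension}\,(2), $\D\ang{X}$ does not change when we functorially complete $X$ to an $\infty$-category by filling inner horns. Lemma \ref{yoneda} therefore gives restriction maps, natural in $X$ and $\D$,
\begin{equation}\label{restriction}
\Der(\D_{\C{C}_X},\D)\To M_X(\D).
\end{equation}

Now let $\C{C}$ be compact. The presheaf on $\St^c$ represented by $\C{C}$ is the colimit of those represented by the $\C{C}_X$. So for every presheaf of spaces $H$ on $\St^c$,
\begin{equation}\label{absolute}
H(\C{C})\simeq\lim_XH(\C{C}_X).
\end{equation}
Take $H=\Pi\Map_{\St}(-,\C{C}')$. Then $H(\C{C}_X)\simeq M_X(\D_{\C{C}'})$ by Proposition \ref{extension}\,(4), so \eqref{limit} and \eqref{absolute} give the equivalence in the statement. Applied to the compact objects $\C{C}_X$, this equivalence shows that \eqref{restriction} is invertible for $\D=\D_{\C{C}'}$.

For arbitrary $\D$, write $\D=\colim_\lambda\D_\lambda$ as in Corollary \ref{models}, and take $H(\C{B})=\colim_\lambda\Der(\D_{\C{B}},\D_\lambda)$. Then
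$$H(\C{C})\simeq\lim_XH(\C{C}_X)\simeq\lim_X\colim_\lambda M_X(\D_\lambda)\simeq\lim_XM_X(\D)\simeq\Der(\D_{\C{C}},\D).$$
This holds for every compact object in place of $\C{C}$, in particular for $\C{C}_X$. Hence \eqref{restriction} is an equivalence for all $\D$, and so $\D_{\C{C}_X}$ is compact. Since $\C{C}$ is a retract of some $\C{C}_X$, the derivator $\D_{\C{C}}$ is compact too.
\end{proof}

For an $\infty$-category $\C{X}=\Ind(\C{X}^c)$, let $\ho_2(\C{X}^c)$ be the $(2,1)$-category obtained by applying $\Pi$ to the mapping spaces of $\C{X}^c$. We put
$$\gamma\colon\C{X}\To\C{X}^\flat=\Ind(\ho_2(\C{X}^c)).$$
Thus $\C{X}^\flat$ consists of presheaves of groupoids on $\C{X}^c$, and $\gamma Y=\Pi\Map(-,Y)$. If $\C{Y}$ is a $(2,1)$-category with filtered colimits, then finitary functors from $\C{X}$ or from $\C{X}^\flat$ to $\C{Y}$ are both the same as arbitrary functors $\C{X}^c\to\C{Y}$ \cite[5.3.5.10]{Lur09}. So $\gamma$ is the universal finitary functor to a $(2,1)$-category.

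\begin{proof}[Proof of Theorem \ref{universal}]
We must show that the induced finitary functor $\St^\flat\to\Der$ is an equivalence. By Proposition \ref{compact}, its restriction to $\ho_2(\St^c)$ is fully faithful with values in compact objects. Hence it is fully faithful \cite[5.3.5.11]{Lur09}. Its essential image is then closed under filtered colimits and contains every $\D_{\C{C}}$, so it is all of $\Der$ by Corollary \ref{models}.
\end{proof}

For localization we need a variant. Let $\Der_+$ consist of pairs $(\D,N)$, where $N$ is a set of isomorphism classes of objects of $\D(e)$. A morphism $(\D,N)\to(\D',N')$ is an exact morphism which takes $N$ into $N'$. Define $\St_+$ in the same way.

\begin{cor}\label{pairs}
Theorem \ref{universal} also holds for $\St_+\to\Der_+$.
\end{cor}

\begin{proof}
A filtered colimit of pairs is the underlying colimit with the union of the images of the sets $N$. Mapping spaces of pairs are unions of components of the underlying mapping spaces. So the pairs $(\C{C},N)$ with $\C{C}$ compact and $N$ finite are compact in both categories, and Proposition \ref{compact} identifies their groupoids of morphisms. They generate both categories under filtered colimits. Indeed, $N$ is the union of its finite subsets, and a finite set of objects lifts to some stage of any filtered colimit. We conclude by \cite[5.3.5.11]{Lur09} again.
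\end{proof}

\section{The proof of Theorem \ref{main}}

Let $\C{T}$ be a compactly generated stable $\infty$-category. The presheaves in $\C{T}^\flat$ preserve finite products and $\C{T}^c$ is additive. So we may regard $\C{T}^\flat$ as a full subcategory of the additive presheaves of connective spectra on $\C{T}^c$. Its objects have homotopy groups in degrees $0$ and $1$, and $\gamma$ preserves finite direct sums. For $H$ in $\C{T}^\flat$ and $P$ in $\C{T}^c$ we have
\begin{equation}\label{shift}
\pi_1H(P)\cong\pi_0H(\Sigma P),
\end{equation}
naturally in $H$, since both sides are finitary in $H$ and they agree on $\C{T}$.

In the rest of this section we assume that $\ho(\C{T}^c)$ is equivalent to a countable category, as it is for $\C{T}=\Sp$. We use the following theorem, which goes back to Adams \cite{Ada71} for spectra and is due to Neeman \cite{Nee97} in general; see also \cite{CS98}. \emph{Every cohomological functor on $\ho(\C{T}^c)$ is isomorphic to $hX=[-,X]$ for some $X$ in $\C{T}$, and has projective dimension at most $1$ among additive presheaves of abelian groups.}

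\begin{prop}\label{adams}
The functor $\gamma$ induces an equivalence $\ho(\C{T})\simeq\ho(\C{T}^\flat)$.
\end{prop}

\begin{proof}
Write an object $X$ of $\C{T}$ as a directed colimit of compact objects $X_\alpha$. Then $\Map(\gamma X,H)=\Omega^\infty\lim_\alpha H(X_\alpha)$. The standard complex with terms $\bigoplus_{\alpha_0\leq\cdots\leq\alpha_s}hX_{\alpha_0}$ is a projective resolution of $hX$. So for every additive presheaf of abelian groups $L$,
$${\lim_\alpha}^sL(X_\alpha)=\Ext^s(hX,L)=0,\qquad s\geq2.$$
For every additive presheaf of spectra $H$, the Bousfield--Kan spectral sequence therefore reduces to exact sequences
\begin{equation}\label{milnor}
0\to{\lim_\alpha}^1\pi_{n+1}H(X_\alpha)\To\pi_n\lim_\alpha H(X_\alpha)\To\lim_\alpha\pi_nH(X_\alpha)\to0.
\end{equation}

First let $H$ be the fiber of $\Map(-,Y)\to\gamma Y$, as a presheaf of spectra. Its homotopy groups lie in degrees $\geq2$, so $\pi_n\lim_\alpha H(X_\alpha)=0$ for $n\leq0$. Hence $[X,Y]\to[\gamma X,\gamma Y]$ is bijective.

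Now let $H$ be an object of $\C{T}^\flat$. The functor $\pi_0H$ is a filtered colimit of representable functors, so it is cohomological, and there is an isomorphism $hX\cong\pi_0H$ for some $X$. This isomorphism is an element of $\lim_\alpha\pi_0H(X_\alpha)$. By \eqref{milnor} it lifts to a map $\gamma X\to H$, which is an equivalence by \eqref{shift}.
\end{proof}

A \emph{Verdier sequence} in $\St$ is one of the form $\C{N}\to\C{C}\to\C{C}/\C{N}$, where $\C{N}$ is a thick subcategory.

\begin{prop}\label{general}
Let $E\colon\St\to\C{T}$ be finitary. There is a functor $\mathbf{E}\colon\Der\to\ho(\C{T})$ with a natural isomorphism $\mathbf{E}(\D_{\C{C}})\cong E(\C{C})$, such that $[P,\mathbf{E}(-)]$ is finitary for every compact $P$. If $E(0)=0$ and $E$ takes Verdier sequences to cofiber sequences, then every short exact sequence in $\Der$ induces a natural exact triangle
$$\mathbf{E}(\D')\To\mathbf{E}(\D)\To\mathbf{E}(\D'')\To\Sigma\mathbf{E}(\D').$$
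\end{prop}

\begin{proof}
By Theorem \ref{universal}, $\gamma E$ extends to a finitary functor $\bar E\colon\Der\to\C{T}^\flat$. We define $\mathbf{E}$ as the composite
$$\Der\stackrel{\bar E}\To\C{T}^\flat\To\ho(\C{T}^\flat)\simeq\ho(\C{T}).$$
It extends $E$, and $[P,\mathbf{E}(\D)]=\pi_0\bar E(\D)(P)$ is finitary in $\D$.

Let $\Ex\subset\Der^{[2]}$ be the full subcategory of short exact sequences. It is closed under filtered colimits. Let $U\colon\Ex\to\Der_+$ be the finitary functor which sends $\D'\to\D\to\D''$ to $(\D,N)$, where $N$ is the kernel of $\D(e)\to\D''(e)$. We claim that $U$ is fully faithful. The category $\D'(I)$ is equivalent to the full subcategory of $\D(I)$ of objects with values in $N$, and $\D''(I)$ is the corresponding localization. So a morphism of pairs restricts to the first terms and descends to the third terms, uniquely up to unique isomorphism. The restriction is exact because $\D'\to\D$ reflects zero objects and cocartesian squares. The morphism on third terms is exact because every cocartesian square in $\D''$ lifts, up to isomorphism, to one in $\D$: lift the underlying span and take its pushout. This proves the claim.

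For $(\C{C},N)$ in $\St_+$, let $\C{N}$ be the thick subcategory generated by $N$, and let $V(\C{C},N)$ be the Verdier sequence $\C{N}\to\C{C}\to\C{C}/\C{N}$. The functor $V$ is finitary, and we check that the associated sequence of derivators is short exact. Clearly $\ho(\C{N}^I)$ is the kernel of $\ho(\C{C}^I)\to\ho((\C{C}/\C{N})^I)$. The functor
$$\ho(\C{C}^I)/\ho(\C{N}^I)\To\ho((\C{C}/\C{N})^I)$$
is an equivalence for $I=e$. For general $I$ it is bijective on morphisms out of the objects $a_!t$, because the adjunction between $a_!$ and $a^*$ descends to the Verdier quotients. By Lemma \ref{generation} it is an equivalence.

By Corollary \ref{pairs}, $V$ induces a finitary functor $\bar V\colon\Der_+\to\Ex$. Consider also the endofunctor of $\Der_+$ which replaces $N$ by its thick closure. It is finitary and agrees with $U\bar V$ on $\St_+$, so it is equivalent to $U\bar V$. Hence $U\bar VU\simeq U$, and $\bar VU\simeq1$ by the claim.

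Let $\C{S}\simeq\C{T}^{[1]}$ be the $\infty$-category of cofiber sequences in $\C{T}$. Its compact objects are the sequences of compact objects, so Proposition \ref{adams} applies to it. By hypothesis, applying $E$ to $V$ defines a finitary functor $\St_+\to\C{S}$, which induces $W\colon\Der_+\to\C{S}^\flat$. The forgetful functor $\C{S}\to\C{T}^{[2]}$ induces $\omega\colon\C{S}^\flat\to(\C{T}^\flat)^{[2]}$. The finitary functors $\omega W$ and $\bar E^{[2]}\bar V$ agree on $\St_+$, so they are equivalent. It follows that $\omega WU\simeq\bar E^{[2]}$ on $\Ex$. Consequently, the functor
$$\Ex\stackrel{WU}\To\ho(\C{S}^\flat)\simeq\ho(\C{S})$$
assigns to each short exact sequence a cofiber sequence whose image in $\ho(\C{T})$ is naturally isomorphic to $\mathbf{E}(\D')\to\mathbf{E}(\D)\to\mathbf{E}(\D'')$. Its connecting map completes the required triangle.
\end{proof}

To return to Waldhausen categories we recall two facts. Let $\C{W}$ be as in Corollary \ref{waldhausen}, and let $\C{C}$ be its $\infty$-categorical localization. Then $\C{C}$ is pointed, has finite colimits, and $\D_{\C{W}}\simeq\D_{\C{C}}$ \cite[\S\S7.5--7.6]{Cis19}. Moreover $K(\C{W})\simeq K(\C{C})$ \cite[\S7.2]{BGT13}. Both equivalences are natural.

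\begin{proof}[Proof of Theorem \ref{main}]
Connective $K$-theory $K\colon\St\to\Sp$ is finitary \cite[\S7]{BGT13}. It takes Verdier sequences to cofiber sequences, by Waldhausen's fibration theorem \cite[1.6.4]{Wal85}, see also \cite{HLS24}. Let $\KK$ be the functor given by Proposition \ref{general}. It satisfies (2) and the first part of (1). The second part follows from the two facts above, for bounded complexes in $\C{E}$, and from the Gillet--Waldhausen theorem \cite[1.11.7]{TT90}, \cite{Cis02}.

For (3), the sequence
$$\D\stackrel{1_!}\To\D([1]\times-)\stackrel{0^*}\To\D$$
is short exact, and the cone is a retraction of $1_!$. So the triangle in (2) splits as claimed. The last assertion is Theorem \ref{universal} for $\C{Y}$ the category of abelian groups.
\end{proof}

\begin{proof}[Proof of Corollary \ref{waldhausen}]
Let $\C{C}$ be the localization of $\C{W}$, and let $\C{C}^{s}$ be the colimit of $\C{C}\to\C{C}\to\cdots$ along the suspension. It is stable, and $K(\C{C})\simeq K(\C{C}^{s})$ because suspension induces $-1$ on $K$-theory. The derivator of $\C{C}^{s}$ is the levelwise colimit of $\D_{\C{W}}\to\D_{\C{W}}\to\cdots$ along the suspension. This morphism is a composite of restrictions and Kan extensions, so any equivalence $\D_{\C{W}}\simeq\D_{\C{W}'}$ commutes with it up to isomorphism. Thus the two stabilizations have equivalent derivators, and Theorem \ref{main}\,(1) applies.
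\end{proof}

\begin{rem}\label{others}
Proposition \ref{general} applies to every localizing invariant with values in spectra, in the sense of \cite{BGT13}. Examples are nonconnective $K$-theory and $THH$. The functor $TC(-;p)$ is not finitary, but it is the limit of a tower of localizing invariants $TC^n$ \cite[\S10]{BGT13}. Taking for $\C{T}$ the $\infty$-category of towers of spectra, we see that it also extends to $\Der$ and satisfies localization.
\end{rem}

\section{The proof of Theorem \ref{example}}

We use the notation of the introduction, with homological degrees. The ideal $\mathfrak{m}$ is the union of a strictly increasing chain of principal ideals $\mathfrak{m}_\alpha\cong R$, $\alpha<\omega_2$. So it is generated by $\aleph_2$ elements and no fewer. Osofsky's theorem \cite{Oso67} says that an ideal of a valuation domain which needs exactly $\aleph_n$ generators has projective dimension $n+1$. This gives the map $\theta\neq0$ and the exact triangle
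$$G[2]\To M\stackrel{q}\To\mathfrak{m}\stackrel{\theta}\To G[3]$$
in the derived $\infty$-category $\C{D}$ of $R$. Note that $B=R\ltimes(\mathfrak{m}\oplus G[2])[1]$.

\begin{lem}\label{split}
There is an equivalence $\gamma(\mathfrak{m}\oplus G[2])\simeq\gamma M$ in $\C{D}^\flat$.
\end{lem}

\begin{proof}
Since $H_1(M)=0$, the map $q$ induces an equivalence
$$\Map(\gamma\mathfrak{m},\gamma M)=\lim_\alpha\Pi\Map(\mathfrak{m}_\alpha,M)\simeq\lim_\alpha\Hom_R(\mathfrak{m}_\alpha,\mathfrak{m})=\Map(\gamma\mathfrak{m},\gamma\mathfrak{m}).$$
So $\gamma q$ has a section. In particular $[P,M]\to[P,\mathfrak{m}]$ is surjective for all perfect complexes $P$, and the long exact sequences of the triangle break into short ones. The section and $G[2]\to M$ therefore define a map $\gamma\mathfrak{m}\oplus\gamma(G[2])\to\gamma M$ which is bijective on $\pi_0$ and $\pi_1$ at every $P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{example}]
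The functor $\C{D}\to\Der$ which sends $L$ to the derivator of $\Perf(R\ltimes L[1])$ is finitary, so it factors through $\C{D}^\flat$. By Lemma \ref{split}, the derivators of $\Perf(A)$ and $\Perf(B)$ are equivalent.

Suppose that $\Perf(A)\simeq\Perf(B)$. Then there is a perfect $B$-module $P$ whose endomorphism ring spectrum is $A$. Let $k=R/\mathfrak{m}$. The lowest homology group of a nonzero perfect $B$-module is finitely generated over $R$. By Nakayama's lemma, its degree does not change under the derived functor $-\otimes_Bk$. Let $a\leq b$ be the lowest and highest degrees of $H_*(P\otimes_Bk)$. Then the lowest homology groups of $P$ and of its dual $P^\vee$ are in degrees $a$ and $-b$, and
$$H_{a-b}(A)\cong H_{a-b}(P\otimes_BP^\vee)\cong H_a(P)\otimes_RH_{-b}(P^\vee)\neq0.$$
As $A$ is connective, $a=b$. Lifting a basis of $H_a(P\otimes_Bk)$ gives a map $B^r[a]\to P$ whose cone is killed by $-\otimes_Bk$, and is therefore zero. Since $H_0(A)$ is commutative, $r=1$. So $A\simeq B$ as ring spectra.

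The $1$-connective cover of $B$ is a direct sum of two $B$-modules with homology in degrees $1$ and $3$, respectively. The same must then hold for $A$. Restricting along $R\to A$, we find that $M$ is the direct sum of its shifted homology groups in $\C{D}$. This contradicts $\theta\neq0$.
\end{proof}

\section{The proof of Theorem \ref{nogo}}

As in \cite{TV04}, we look for a higher homotopy which $K$-theory detects and derivators do not. Ours is a phantom loop.

For a differential graded ring $\Gamma$, let $\Cell(\Gamma)\subset\Perf(\Gamma)$ be the smallest stable subcategory containing $\Gamma$, and let $L(\Gamma)$ be the loop space of its $K$-theory space. These are functors on the $\infty$-category of differential graded rings, which is the localization of the ordinary category at the quasi-isomorphisms. There is a natural pointed map $GL_1(\Gamma)\to L(\Gamma)$.

\begin{lem}\label{loop}
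There are differential graded rings $\Gamma$ and $\Lambda$ and a loop in $\Map(\Gamma,\Lambda)$ which becomes trivial in $\Der(\D_{\Cell(\Gamma)},\D_{\Cell(\Lambda)})$ but not in $\Map_*(L(\Gamma),L(\Lambda))$.
\end{lem}

\begin{proof}
Let $\Lambda=\Z\ltimes\Z[3]$, so that $GL_1(\Lambda)\simeq\{\pm1\}\times K(\Z,3)$. This ring comes from a simplicial commutative ring. The determinant $BGL(\Lambda)^+\to BGL_1(\Lambda)$ therefore gives a retraction of $GL_1(\Lambda)\to L(\Lambda)$.

The functor $GL_1$, with values in pointed spaces, has the left adjoint $T(Y)=C_*(\Omega\Sigma Y)$. Let $Y=K(\mathbb{Q},1)$ and $\Gamma=T(Y)$. At the base point given by the constant map,
$$\pi_1\Map(\Gamma,\Lambda)=\pi_1\Map_*(Y,K(\Z,3))=H^2(Y;\Z)=\Ext(\mathbb{Q},\Z).$$
Choose an element $\lambda\neq0$. It can be recovered from $L(\lambda)$ by composing with $Y\to GL_1(\Gamma)\to L(\Gamma)$ and with the retraction. So $L(\lambda)$ is non-trivial.

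On the other hand, $Y$ is the colimit of a sequence of circles $Y_m$, and $\lambda$ is trivial on each $T(Y_m)$ because $H^2(S^1;\Z)=0$. Every finite diagram in $\Cell(\Gamma)$ comes from some $\Cell(T(Y_m))$. Hence all components of the modification induced by $\lambda$ are identities.
\end{proof}

In Theorem \ref{nogo}, the null-homotopy of $F(\D')\to F(\D'')$ is the one obtained by factoring $\D'\to\D''$ through the subderivator of zero objects of $\D''$.

\begin{proof}[Proof of Theorem \ref{nogo}]
We first show that $F$ factors through the $(2,1)$-category $\Der$, by a standard device, compare \cite{MR17}. We may assume that $F$ takes values in pointed simplicial sets. Let $\D^{(n)}(I)$ be the category of strings of $n$ composable isomorphisms in $\D(I)$, and let $F'(\D)$ be the diagonal of $n\mapsto F(\D^{(n)})$. Since $\D\simeq\D^{(n)}$, the map $F\to F'$ is a weak equivalence. An $n$-simplex in the nerve of $\Der(\D_1,\D_2)$ is a morphism $\D_1\to\D_2^{(n)}$. It induces $\D_1^{(n)}\to(\D_2^{(n)})^{(n)}\to\D_2^{(n)}$, where the last map is restriction to the diagonal. In this way $F'$ is a simplicial functor on $\Der$.

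For a differential graded ring $\Gamma$, let $\C{F}_\Gamma$ be the category of differential graded modules with a given finite ordered basis in which the differential is strictly triangular. It is strictly functorial in $\Gamma$. With the sequences that split as graded modules, it is a Frobenius exact category. Its projective objects are the contractible modules, which form a subcategory $\C{P}_\Gamma$, and its localization at the homotopy equivalences is $\Cell(\Gamma)$. By \cite{KV87,Ric89}, the total complex gives a Verdier sequence $D^b(\C{P}_\Gamma)\to D^b(\C{F}_\Gamma)\to\Cell(\Gamma)$. As in the proof of Proposition \ref{general}, we obtain a natural short exact sequence
$$\D^b(\C{P}_\Gamma)\To\D^b(\C{F}_\Gamma)\To\D_{\Cell(\Gamma)}.$$

Suppose that $F(\D^b(\C{E}))$ is naturally weakly equivalent to the $K$-theory space of $\C{E}$. Then both $\Omega F'(\D_{\Cell(\Gamma)})$ and $L(\Gamma)$ are naturally the homotopy fiber of the map of $K$-theory spaces induced by $\C{P}_\Gamma\subset\C{F}_\Gamma$. These two functors of $\Gamma$ are thus equivalent on the ordinary category of differential graded rings, and hence on its localization. The first one sends the loop of Lemma \ref{loop} to a trivial loop and the second one does not. This is a contradiction.
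\end{proof}

\begin{rem}
Lemma \ref{loop} also shows that $K\colon\St\to\ho_2(\Sp)$ does not factor through $\Der$. So the target $\ho(\Sp)$ in Theorem \ref{main} cannot even be replaced by the homotopy $2$-category of spectra.
\end{rem}

\end{document}
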